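\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newcommand{\IR}{\mathbb R}\newcommand{\IC}{\mathbb C}
\newcommand{\cP}{\mathcal P}\newcommand{\cU}{\mathcal U}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}\newcommand{\cM}{\mathcal M}\newcommand{\cK}{\mathcal K}
\newcommand{\bu}{\mathbf u}\newcommand{\bz}{\mathbf z}\newcommand{\by}{\mathbf y}
\newcommand{\be}{\mathbf e}\newcommand{\bg}{\mathbf g}\newcommand{\bn}{\mathbf n}
\newcommand{\bF}{\mathbf F}\newcommand{\bG}{\mathbf G}\newcommand{\bV}{\mathbf V}
\newcommand{\bone}{\mathbf 1}
\newcommand{\bsigma}{\boldsymbol\sigma}\newcommand{\btau}{\boldsymbol\tau}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
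\newcommand{\fm}{\mathfrak m}\newcommand{\ft}{\mathfrak t}\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}\newcommand{\fg}{\mathfrak g}
\newcommand{\GD}{\Gamma_{\mathrm D}}\newcommand{\GN}{\Gamma_{\mathrm N}}
\newcommand{\gD}{g_{\mathrm D}}\newcommand{\gN}{g_{\mathrm N}}
\newcommand{\di}{\,\mathrm d}
\newcommand{\N}[1]{\|#1\|}
\newcommand{\jmp}[1]{[\![#1]\!]}
\newcommand{\mvl}[1]{\{\!\!\{#1\}\!\!\}}
\newcommand{\DG}{_{\mathrm{DG}}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Exponential convergence of space--time discontinuous Galerkin\\
approximations of acoustic waves with propagating singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
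\maketitle

\begin{abstract}
We consider the acoustic wave equation in a polygon filled with a piecewise homogeneous medium ($d=2$), or in a polyhedron filled with a homogeneous one ($d=3$). The data are piecewise analytic. The source and the initial values may jump, and no compatibility between initial and boundary values is required, so the solution is singular along reflected, refracted and repeatedly diffracted wave fronts. For every finite time horizon, we
(a) prove that the solution has weighted analytic regularity with respect to a fixed algebraic hypersurface of space--time, and
(b) show that a space--time DG method on meshes graded geometrically towards such a hypersurface converges at the rate $\exp(-bN^{1/(2d+2)})$, where $N$ is the total number of degrees of freedom.
For the same class of data, no full or sparse discretization with space--time product basis functions can guarantee a rate better than $N^{-1/2}$.
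\end{abstract}

\section{Introduction}\label{s:Intro}
Waves in polygons and polyhedra have singularities of two kinds. Those of the first kind are stationary, and sit at corners, edges and junctions of materials. Those of the second kind travel. They are created by any jump in the data, and by any mismatch between initial and boundary values: a constant initial pressure together with a homogeneous Dirichlet condition is enough. The resulting fronts are reflected and refracted, they generate head waves along interfaces, and each time they meet a corner they emit a new front.

For elliptic problems in such domains, piecewise analytic data lead to exponential convergence of $hp$ finite elements. The purpose of this paper is to prove the corresponding statement for the wave equation, in the presence of singularities of both kinds. A discretization that is genuinely posed in space--time is essential, because the mesh has to follow the fronts.

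\subsection{Previous results}
Our starting point is the work of Bansal--Moiola--Perugia--Schwab \cite{BMPS}. Building on the DG formulations of Monk--Richter \cite{MR} and Moiola--Perugia \cite{MP}, and on the corner-weighted regularity used by M\"uller--Schwab \cite{MS}, they prove algebraic convergence rates on corner-refined prismatic meshes, for polygons with piecewise constant wave speed. They also propose a sparse variant of their scheme. Their regularity assumption holds for smooth, compactly supported data, and excludes travelling discontinuities. Convergence in the polynomial degree and polyhedral domains are left open there. A convergence proof for a sparse conforming scheme was recently given by Ferrari--Moiola--Perinati--Perugia \cite{FMPP}, under regularity and compatibility assumptions. Algebraic rates are also known for $hp$ time-domain boundary elements on quasi-uniform meshes \cite{GOSS} and, in weak norms, for rough solutions \cite{CDHL}. Exponential approximation is classical for solutions that are analytic near the closed space--time cylinder; see \cite{BGL} for Trefftz spaces.

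For elliptic problems, weighted analytic regularity and exponential convergence go back to Babu\v ska--Guo \cite{BG}; see \cite{CDN,SSW} for polyhedra. Perugia--Schwab--Zank \cite{PSZ} obtain exponential convergence in time for parabolic problems with incompatible data. These results depend on smoothing properties that the wave equation does not have.

The singularities of waves in nonsmooth domains have been studied in depth. We mention Borovikov \cite{Bor}, the functional calculus on cones of Cheeger--Taylor \cite{CT}, and the propagation and diffraction theorems of \cite{GL,Leb,MVW}. Ford--Hassell--Hillairet \cite{FHH} describe the propagator of a homogeneous flat surface after one or two diffractions along shadow boundaries. For penetrable wedges no general closed-form solution is available. Croisille--Lebeau \cite{CL} and Kunz--Assier \cite{KA} study the analytic continuation of the associated spectral functions. An $hp$ analysis needs more than the position and strength of the singularities. It needs bounds on derivatives of all orders, which remain uniform where fronts touch each other, the interfaces and the corners. We are not aware of such bounds, nor of an exponential convergence result for time-dependent waves with diffracted fronts.

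\subsection{Contributions}
Firstly, we prove a \emph{weighted analytic regularity theorem} (Theorem~\ref{th:reg}). It is phrased in a class of functions that we call \emph{tame}. Roughly, a function is tame if it extends holomorphically, with polynomial bounds, to the complex regions on which each of finitely many fixed polynomials changes by a small relative amount. Piecewise analytic data are tame, and we show that tame data produce tame solutions. This holds in polygons with any finite number of materials and mixed boundary conditions, which is the geometric setting of \cite{BMPS}, and in homogeneous polyhedra. There is no restriction on the angles, the contrast or the time horizon.

Secondly, we prove \emph{exponential convergence} (Theorem~\ref{th:main}). The mesh is cut out by geometrically spaced level sets of finitely many fixed polynomials, and the discrete functions are ordinary polynomials in $(x,t)$ on each element. With $N$ degrees of freedom in the whole cylinder $Q=\Omega\times(0,T)$, the DG approximation of $\bu=(v,\bsigma)$ satisfies
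\[
\N{\bu-\bu_h}_{L^2(Q)}+\N{\bu-\bu_h}_{L^2(\Omega\times\{T\})}\le C\exp\big(-bN^{1/(2d+2)}\big).
\]
Accuracy $\varepsilon$ thus requires $O(|\log\varepsilon|^{6})$ unknowns in a polygon and $O(|\log\varepsilon|^{8})$ in a polyhedron. The full and sparse spaces of \cite{BMPS,FMPP} may require at least a constant times $\varepsilon^{-2}$ unknowns, whatever the degrees and the grading (Remark~\ref{rem:lower}).

The proof has three main parts. The first is the stability of tame functions under integration and under limits with an algebraic rate. It is modelled on the preparation and integration theorems of Lion--Rolin \cite{LR} and Cluckers--Miller \cite{CM}, and on the holomorphic parametrizations of Yomdin \cite{Yom} and Binyamini--Novikov \cite{BN}. We need a class that also contains diffraction coefficients which are not known explicitly, and we give direct proofs. The second part treats a junction of several media by a finite recursion for Laplace transforms. The idea of such a recursion is that of \cite{CL}, and the relations that we iterate are a weak form of the global relations of Fokas \cite{Fok}. The third part is polynomial approximation on elements of arbitrary shape, based on the Cauchy--Fantappi\`e formula in the manner of the Oka--Weil theorem.

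Some comments on the scope are needed. Our scheme extends the fluxes of \cite{BMPS} to curved faces and adds two known devices, an exponential weight in time \cite{Fre,FMPP} and a least-squares volume term \cite{HH,IMS}. We assume exact integration. The polynomials that define the mesh are obtained from the geometry and the singular set of the data by finitely many algebraic operations. Their zero set is in general larger than the union of the fronts, and we do not estimate their number or the constant $b$. Heterogeneous polyhedra are not covered.

\subsection{Outline}
We state the problem in \S\ref{s:IBVP} and develop the calculus of tame functions in \S\ref{s:Tame}. The regularity theorem is proved in \S\ref{s:Reg}. The meshes and the DG method are introduced in \S\ref{s:Mesh} and \S\ref{s:DG}, and the error estimates are proved in \S\ref{s:Err}.

\section{Initial boundary value problem}\label{s:IBVP}
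\subsection{Problem statement}
Let $\Omega\subset\IR^d$ be a bounded Lipschitz polygon ($d=2$) or polyhedron ($d=3$), and let $Q=\Omega\times(0,T)$. The boundary is divided into finitely many segments or plane polygons, each of which belongs to $\GD$ or to $\GN$. If $d=2$, the wave speed $c>0$ is constant on each member of a finite polygonal partition of $\Omega$. If $d=3$, it is constant. For $\bu=(v,\bsigma)$ we consider
\begin{equation}\label{eq:IBVP}
\left\{\begin{aligned}
&\cL\bu:=\big(c^{-2}\partial_tv+\nabla\cdot\bsigma,\ \partial_t\bsigma+\nabla v\big)=\bF=(F_v,\bF_\sigma)&&\text{in }Q,\\
&\bu(\cdot,0)=\bu_0=(v_0,\bsigma_0)&&\text{in }\Omega,\\
&v=\gD\ \text{ on }\GD\times(0,T),\qquad \bsigma\cdot\bn_\Omega=\gN\ \text{ on }\GN\times(0,T).
\end{aligned}\right.
\end{equation}
Tame functions are defined in \S\ref{s:Tame}. They include the functions that are piecewise analytic on a finite semialgebraic partition of a bounded set, with each piece analytic up to the boundary of its cell. Our assumption on the data is the following.
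\begin{itemize}
\item[(D)] For some $q>2$, the fields $\bF\in L^q(Q)$ and $\bu_0\in L^q(\Omega)$ are tame. The boundary data are attained by a tame, compactly supported Lipschitz field $\bu_g$ on $\IR^{d+1}$.
\end{itemize}
No relation between $\bu_0$ and $\bu_g$ is assumed.

Near any point of $\overline\Omega$, the domain, the wave speed and the boundary conditions coincide with those of a cone, which we call the \emph{tangent cone}. For the error analysis, but not for the regularity theorem, we also assume:
\begin{itemize}
\item[(G)] The tangent cone at each boundary point is mapped onto $\{y\in\IR^d:y_1,y_2>0\}$ by a piecewise linear homeomorphism, in such a way that each of the two faces carries only one type of boundary condition.
\end{itemize}
This always holds if $d=2$, and it holds for $d=3$ if $\GD$ or $\GN$ is empty.

\subsection{Variational solutions}
Let $V$ be the space of $H^1(\Omega)$ functions that vanish on $\GD$. Let $H_{\mathrm N}$ be the space of $\btau\in H(\operatorname{div};\Omega)$ with $(\nabla\cdot\btau,\varphi)=-(\btau,\nabla\varphi)$ for all $\varphi\in V$, and set $\sA_0:=\operatorname{diag}(c^{-2},I_d)$. The operator $\bu\mapsto\sA_0^{-1}(\nabla\cdot\bsigma,\nabla v)$ with domain $V\times H_{\mathrm N}$ is skew-adjoint in $L^2$ with the weight $\sA_0$. For homogeneous boundary conditions, \eqref{eq:IBVP} therefore has a unique mild solution, and
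\begin{equation}\label{eq:energy}
\N{\bu}_{C^0([0,T];L^2(\Omega))}\lesssim\N{\bu_0}_{L^2(\Omega)}+\N{\bF}_{L^2(Q)}.
\end{equation}
In general, $\bu-\bu_g$ is defined as the mild solution with data $\bF-\cL\bu_g$ and $\bu_0-\bu_g(\cdot,0)$.

We also use the second-order problem
\begin{equation}\label{eq:W}
(c^{-2}\partial_t^2U,\varphi)+(\nabla U,\nabla\varphi)=(f,\varphi)+(\bG,\nabla\varphi)\quad\forall\varphi\in V,\qquad U=0\ \text{ for }t<0,
\end{equation}
posed in $\Omega$ or in a cone, with the corresponding space $V$. By the spectral theorem for $\Lambda:=-c^2\Delta$, its solution satisfies
\begin{equation}\label{eq:Wbound}
\N{U}_{C^0([0,T];L^2)}\lesssim\N{f}_{L^2}+\N{\bG}_{L^2}.
\end{equation}
The local energy inequality, applied to time primitives of $U$, shows that the speed of propagation is at most $c_{\max}:=\max c$.

Write $J:=\int_0^t$. If $\bu$ solves \eqref{eq:IBVP} with homogeneous boundary conditions, then $J\bu\in C^0([0,T];V\times H_{\mathrm N})$. Integration of the equations shows that $U:=J^2v\in C^1([0,T];V)\cap C^2([0,T];L^2)$ solves \eqref{eq:W} with
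\begin{equation}\label{eq:fG}
f=JF_v+c^{-2}v_0,\qquad\bG=t\bsigma_0+J^2\bF_\sigma,
\qquad\text{and that}\qquad J\bsigma=\bG-\nabla U.
\end{equation}

\section{Tame functions}\label{s:Tame}
We use standard properties of semialgebraic sets and functions, for which we refer to \cite{BCR}. Complex-valued functions are called semialgebraic if their real and imaginary parts are.

\subsection{Definition and first properties}
Throughout, $\cP$ denotes a finite set of nonzero real polynomials on $\IR^n$ that contains the coordinates. We write $D$ for their largest degree and $Z(\cP)$ for the union of their real zero sets. For $x\in\IR^n\setminus Z(\cP)$ and $0<\delta\le\frac12$, set
\[
\varpi_\cP(x):=1+|x|+\sum_{P\in\cP}|P(x)|^{-1},
\]
and let $\cU_{\cP,\delta}(x)$ be the connected component containing $x$ of
\[
\{z\in\IC^n:\ |P(z)-P(x)|<\delta|P(x)|\ \ \forall P\in\cP\}.
\]

\begin{defin}\label{def:tame}
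A function $g$ on $\IR^n$ is \emph{tame of type $(\cP,\delta,M)$} if, after a change on a null set, it is real analytic off $Z(\cP)$, and its germ at every $x\notin Z(\cP)$ extends holomorphically to $\cU_{\cP,\delta}(x)$ with $|g|\le B\varpi_\cP(x)^M$ there. The smallest such $B$ is the \emph{tame norm} of $g$. A function on a subset of $\IR^n$ is tame if its extension by zero is. A family $(g_\eta)_{0<\eta\le1}$ is \emph{moderate} if its members have a common type and tame norms $O(\eta^{-k})$ for some $k$.
\end{defin}

Tameness is preserved when $\cP$ or $M$ is enlarged, or $\delta$ is decreased. All statements on tameness below are \emph{quantitative}, as their proofs show. The type of the result depends only on the types of the inputs and on the fixed parameters, namely exponents, bounds for the supports, and semialgebraic sets and maps. Its tame norm is bounded linearly in terms of the stated norms of each input. In particular, moderate families are mapped to moderate families, provided that the other stated norms also grow at most like a power of $1/\eta$.

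We say that $g$ \emph{varies by $\varepsilon$} on $\cU_{\cP,\delta}(x)$ if its germ at $x$ extends holomorphically to this set with $|g(z)-g(x)|\le\varepsilon|g(x)|$.

\begin{lemma}\label{lem:alg}
For each semialgebraic $g:\IR^n\to\IC$ there are $\cP$ and $M$ with the following property. For every $\varepsilon>0$ there is $\delta>0$ such that $g$ varies by $\varepsilon$ on $\cU_{\cP,\delta}(x)$ for all $x\notin Z(\cP)$. Moreover, either $g(x)=0$ or $\varpi_\cP(x)^{-M}\lesssim|g(x)|\lesssim\varpi_\cP(x)^M$.
\end{lemma}
\begin{proof}
We may assume that $g$ is real. It is continuous off the zeros of a polynomial $P_0\ne0$, and $F(x,g(x))=0$ for a square-free polynomial $F(x,y)\neq0$, which we take divisible by $y$. Let $y_i$ be the roots of $F$ in $y$, and $F_{\rm top}$ its leading coefficient. For large $k$,
\[
H(x,y):=F_{\rm top}(x)^k\prod_{i\ne j}(y-y_i+y_j)=\sum_{l=0}^mH_l(x)y^l
\]
is a polynomial with $H_0H_m\not\equiv0$. Let $\cP$ contain $P_0$, $F_{\rm top}$ and all nonzero $H_l$. The roots $y_i$ are then simple and can be continued along every path in $\cU:=\cU_{\cP,\delta}(x)$.

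We use Ostrowski's argument for the relative continuity of roots. Let $r_1,\dots,r_m$ be the roots of $H(x,\cdot)$. If $z\in\cU$ and $H(z,y)=0$, then
\[
|H_m(x)|\prod_l|y-r_l|=|H(x,y)-H(z,y)|\le\delta\sum_l|H_l(x)||y|^l\le\delta|H_m(x)|\prod_l(|y|+|r_l|).
\]
For small $\delta$, this gives $|y-r_l|\le3\delta^{1/m}|r_l|$ for some $l$. Along a path from $x$, each difference $y_i-y_j$ therefore stays in one component of a union of $m$ such discs. Its relative change tends to zero with $\delta$, uniformly in $x$ and in the path.

Choose $\theta$ with $|\Re(e^{i\theta}r_l)|\ge c_m|r_l|$ for all $l$, where $c_m>0$ depends only on $m$. For small $\delta$, the order of the numbers $\Re(e^{i\theta}y_i)$ cannot change along a path. Hence each root is single-valued on $\cU$. Near $x$, both $g$ and $0$ are roots, so $g$ either vanishes or is one of the differences. This proves the first assertion. The second follows from Cauchy's bound for the roots of $H$ and of its reciprocal polynomial.
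\end{proof}

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(i)] Semialgebraic functions are tame. So are sums and products of tame functions, and their partial derivatives, taken off $Z(\cP)$.
\item[(ii)] Let $g$ be tame, and let $\Phi:E\subset\IR^k\to\IR^n$ be a semialgebraic map under which preimages of null sets are null. Then $g\circ\Phi$ is tame on $E$.
\item[(iii)] Let $\Phi:E\to(\IC\setminus\{0\})^k$ be semialgebraic. Suppose that, for fixed $\varepsilon$ and $m$, the function $G$ is holomorphic on the polydiscs $\{|\zeta_j-\Phi_j(x)|<\varepsilon|\Phi_j(x)|\}$, $x\in E$, and bounded there by $B\prod_j(|\Phi_j(x)|+|\Phi_j(x)|^{-1})^m$. Then $G\circ\Phi$ is tame on $E$.
\item[(iv)] A function that is real analytic near a compact semialgebraic set is tame on that set.
\end{itemize}
\end{lemma}
\begin{proof}
Since $\cP$ contains the coordinates, $|z-x|\le\delta|x|$ on $\cU_{\cP,\delta}(x)$. It follows that
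\begin{equation}\label{eq:ball}
\cU_{\cP,\delta}(x)\text{ contains the ball of radius }c_0\varpi_\cP(x)^{-D}\text{ about each point of }\cU_{\cP,\delta/2}(x),
\end{equation}
with $c_0>0$ independent of $x$. Cauchy's estimate then gives the assertion on derivatives. The rest of (i) is immediate from Lemma~\ref{lem:alg}. For (iii), apply that lemma to the components of $\Phi$. For (ii), apply it also to the functions $P\circ\Phi$, $P\in\cP$, which are nonzero almost everywhere on $E$; the extension of $\Phi$ then takes its values in $\cU_{\cP,\delta}(\Phi(x))$. For (iv), include the boundary of the set in $Z(\cP)$ and take $\delta$ small.
\end{proof}

\subsection{Limits and integrals}\label{s:LimInt}
The next proofs share some notation. Write points of $\IR^n$ as $(x',y)$ with $y\in\IR$. Label the roots in $y$ of all $P\in\cP$ as semialgebraic functions $y_l(x')=a_l(x')+ib_l(x')$, with $a_1\le\dots\le a_m$. By Lemma~\ref{lem:alg}, there is a family $\cP_1$ on $\IR^{n-1}$ such that, for every $\varepsilon$ and a suitable $\delta_1$, the functions $a_l$, $b_l$, $a_k-a_l$ and the leading coefficients of the $P\in\cP$ vary by $\varepsilon$ on $\cU_{\cP_1,\delta_1}(x')$. We enlarge $\cP_1$ so that, locally off $Z(\cP_1)$, each $P$ is its leading coefficient times a fixed product of factors $y-y_l$. This factorization persists under analytic continuation. Hence:
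\begin{itemize}
\item[$(*)$] If each factor $y-y_l$ is written as a sum of three terms of modulus at most $2|y-y_l|$, and each term changes by a relative amount at most $\varepsilon$, then each $P\in\cP$ changes by a relative amount $O(\varepsilon)$.
\end{itemize}

\begin{lemma}[Adapted coordinates]\label{lem:chart}
For each $\cP$ there are $\cP'\supset\cP$ and a semialgebraic map $\rho:\IR^n\to\IR^n$, with components analytic and nonzero off $Z(\cP')$, such that the following holds. For every $\delta$ there is $\varepsilon>0$ such that, for all $x\notin Z(\cP')$, the germ of $\rho$ at $x$ has an inverse which extends to an injective holomorphic map
\[
\psi_x:\{\zeta:\ |\zeta_k-\rho_k(x)|<\varepsilon|\rho_k(x)|,\ k=1,\dots,n\}\longrightarrow\cU_{\cP,\delta}(x).
\]
This map is real at real points and has Jacobian determinant one.
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=0$ being empty. At $x=(x',y)$, let $k$ be the first index that minimizes $|y-a_k(x')|$, and set $\rho_n(x):=y-a_k(x')$. Off an algebraic hypersurface, $k$ is locally constant and $\rho_n\ne0$. By minimality, the three terms in
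\[
y-y_l=\rho_n+(a_k-a_l)-ib_l
\]
have modulus at most $2|y-y_l|$. Let $\rho_1,\dots,\rho_{n-1}$ and $\psi_{x'}$ be given by the induction hypothesis for $(\cP_1,\delta_1)$, and set
$\psi_x(\zeta',\zeta_n):=\big(\psi_{x'}(\zeta'),\ \zeta_n+a_k(\psi_{x'}(\zeta'))\big)$.
For small $\varepsilon$, this map takes values in $\cU_{\cP,\delta}(x)$ by $(*)$. Its triangular form gives the other properties.
\end{proof}

\begin{remark}
By Cauchy's estimate, a tame function satisfies
$|\partial_\rho^\alpha g|\le B\varpi_\cP^M\varepsilon^{-|\alpha|}\alpha!\prod_k|\rho_k|^{-\alpha_k}$
in these coordinates. These are anisotropic weighted analytic estimates of the kind used for polyhedra in \cite{CDN}. A derivative along a front costs no power of the distance to that front.
\end{remark}

\begin{lemma}[Limits]\label{lem:lim}
Let $g_j$, $j\ge0$, have a common type and tame norms at most $B2^{kj}$. If $\N{g_j-g}_{L^1(\IR^n)}\le B2^{-aj}$ for some $a>0$, then $g$ is tame with norm $\lesssim B$.
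\end{lemma}
\begin{proof}
For every $\theta<1$ there are $r,C>0$ such that every bounded holomorphic function $G$ on the unit polydisc satisfies
\begin{equation}\label{eq:two}
\sup_{|\zeta_1|,\dots,|\zeta_n|\le r}|G|\le C\N{G}_{L^1((-1,1)^n)}^\theta\,(\sup|G|)^{1-\theta}.
\end{equation}
Indeed, the Gagliardo--Nirenberg and Cauchy inequalities give such a bound on $[-\frac12,\frac12]^n$, with an exponent as close to one as we wish. We then apply the two-constants theorem in each variable, and use that the harmonic measure of $[-\frac12,\frac12]$ in the slit unit disc tends to one at the origin.

Fix $\theta$ with $a':=a\theta-k(1-\theta)>0$. Let $(\cP,\delta,M)$ be the common type, and use Lemma~\ref{lem:chart}. By Lemma~\ref{lem:alg}, we can enlarge $\cP'$ and choose $\delta'\le\delta$ so that each $\rho_l$ varies by $r\varepsilon$ on $\cU':=\cU_{\cP',\delta'}(x)$. The identity $\psi_x\circ\rho=\mathrm{id}$ persists on $\cU'$. Apply \eqref{eq:two} to
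\[
G(\zeta):=(g_{j+1}-g_j)\circ\psi_x\big(\rho_1(x)(1+\varepsilon\zeta_1),\dots,\rho_n(x)(1+\varepsilon\zeta_n)\big).
\]
Its supremum is $\lesssim B2^{kj}\varpi_\cP(x)^M$, and a change of variables bounds its $L^1$ norm by $CB2^{-aj}\prod_l|\rho_l(x)|^{-1}$. Hence $|g_{j+1}-g_j|\lesssim B2^{-a'j}\varpi_{\cP'}(x)^{M'}$ on $\cU'$, for a fixed $M'$. Summation over $j$ completes the proof.
\end{proof}

\begin{lemma}[Integrals]\label{lem:int}
Let $g\in L^q(\IR^n)$, $q>1$, be tame and compactly supported. Then its integral with respect to any group of variables is a tame function of the remaining ones.
\end{lemma}
\begin{proof}
It suffices to integrate in the last variable. Let $g$ be supported in $[-R,R]^n$, and add $y\pm R$ to $\cP$. Fix $k$, and work on the semialgebraic set where $-R\le a_k<a_{k+1}\le R$. For $0<\theta<1$, put $Y_\theta:=a_k+\theta(a_{k+1}-a_k)$. Then
\[
Y_\theta-y_l=\begin{cases}\theta(a_{k+1}-a_k)+(a_k-a_l)-ib_l,&l\le k,\\
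-(1-\theta)(a_{k+1}-a_k)-(a_l-a_{k+1})-ib_l,&l>k.\end{cases}
\]
In both cases the two real terms have the same sign, so each term has modulus at most $|Y_\theta-y_l|$. By $(*)$, the map $z'\mapsto(z',Y_\theta(z'))$ sends $\cU_{\cP_1,\delta_1}(x')$ into $\cU_{\cP,\delta}(x',Y_\theta(x'))$, with $\delta_1$ independent of $\theta$.

For $\eta<\theta<1-\eta$ we have $|Y_\theta-y_l|\ge\eta(a_{k+1}-a_k)$, and so $\varpi_\cP(x',Y_\theta)\lesssim\eta^{-D}\varpi_{\cP_1}(x')^{M_1}$ for a fixed $M_1$. The family
\[
G_\eta(x'):=\sum_k(a_{k+1}-a_k)\int_\eta^{1-\eta}g(x',Y_\theta(x'))\di\theta,\qquad\eta<\tfrac12,
\]
is therefore moderate. The part of $[-R,R]^n$ that is omitted has measure $O(\eta)$. By H\"older's inequality, $\N{G_\eta-\int g\di y}_{L^1}\lesssim\eta^{1-1/q}\N g_{L^q}$, and Lemma~\ref{lem:lim} applies.
\end{proof}

\subsection{Mollification}
A rescaled bump function would introduce singular sets that depend on the scale. To avoid this, we fix $r_0\in(0,1]$ and use
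\begin{equation}\label{eq:kernel}
k_\eta(\tau):=C_\eta\,\tau^{10}(r_0-\tau)^{10}e^{-\tau/\eta}\ \text{ on }[0,r_0],\qquad k_\eta:=0\ \text{ elsewhere},\qquad\int k_\eta=1 .
\end{equation}
Since $C_\eta\approx\eta^{-11}$ and $|e^{-z/\eta}|\le1$ for $\Re z>0$, this family is moderate. Its $C^9$ norms grow like a power of $1/\eta$, and $\int\tau^ak_\eta\lesssim\eta^a$ for $a>0$. A \emph{mollification} $g_\eta$ of $g$ is its convolution with $k_\eta(\pm\,\cdot)$ in some or all of the variables of a linear coordinate system. If $g$ is as in Lemma~\ref{lem:int}, then $(g_\eta)$ is moderate by that lemma.

\begin{lemma}\label{lem:moll}
Let $g\in L^q(\IR^n)$, $q>2$, be tame and compactly supported, and let $B$ be the sum of its tame and $L^q$ norms.
\begin{itemize}
\item[(i)] There is $a>0$, depending only on $q$ and the type, such that $\N{g(\cdot+h)-g}_{L^2}\lesssim B|h|^a$ and $\N{g_\eta-g}_{L^2}\lesssim B\eta^a$.
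\item[(ii)] If $\N{g(\cdot,y)-g_0}_{L^1(\IR^{n-1})}\lesssim y$ for small $y>0$, then $g_0$ is tame.
\end{itemize}
\end{lemma}
\begin{proof}
By the sublevel estimate for polynomials, the part of a fixed ball on which $\varpi_\cP>\lambda$ has measure $O(\lambda^{-1/D})$. On this part we use H\"older's inequality. Elsewhere, \eqref{eq:ball} gives $|g(x+h)-g(x)|\lesssim B\lambda^{M+D}|h|$ if $|h|\le\frac12c_0\lambda^{-D}$. The choice $\lambda=|h|^{-1/(2M+2D)}$ proves the first bound in (i), and the second follows by averaging. For (ii), apply Lemmas~\ref{lem:int} and~\ref{lem:lim} to $\int k_\eta(y)g(\cdot,y)\di y$.
\end{proof}

\section{Solution regularity}\label{s:Reg}
\begin{theorem}\label{th:reg}
Under assumption {\rm(D)}, the solution $\bu$ of \eqref{eq:IBVP} is tame in $Q$. Its type depends only on $\Omega$, $\GD$, $c$, $T$, $q$ and the type of the data.
\end{theorem}

We first treat the tangent cones, and assemble the results in \S\ref{s:glue}.

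\subsection{Reduction to tangent cones}
We let the data of \eqref{eq:W} depend on a parameter $\lambda\in\IR^k$, $k\ge0$. A cone $X$ \emph{propagates tameness} if, for all $k$, $T$ and $q>2$, and for all tame, compactly supported $f,\bG\in L^q(X\times\IR_+\times\IR^k)$, the solution $U(x,t,\lambda)$ is tame on $X\times(0,T)\times\IR^k$. This is again meant quantitatively.

\begin{lemma}\label{lem:smooth}
Fix a subdivision of $X$ into simplicial cones $S$. To show that $X$ propagates tameness, it suffices to treat $\bG=0$ and tame $f\in C^6(\IR^{d+1+k})$ with compact support in one of the sets $\overline S\times[0,\infty)\times\IR^k$, with a bound in terms of the tame and $C^6$ norms of $f$.
\end{lemma}
\begin{proof}
By linearity, we may assume that the data are supported in one such set. Mollify them with $k_\eta$ in $t$, in $\lambda$, and in coordinates in which $S$ is the positive orthant. The supports remain in the same set, so $(\bG_\eta,\nabla\varphi)=-(\nabla\cdot\bG_\eta,\varphi)$. The sources $f_\eta-\nabla\cdot\bG_\eta$ are moderate, and their $C^6$ norms grow polynomially. The corresponding solutions $U_\eta$ are then moderate, and have supports in a fixed bounded set. By \eqref{eq:Wbound} and Lemma~\ref{lem:moll}(i), $\N{U_\eta-U}_{L^2}\lesssim\eta^a$. Lemma~\ref{lem:lim} concludes the proof.
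\end{proof}

\begin{lemma}\label{lem:local}
Let $U$ solve \eqref{eq:W} in $\Omega$ or in a cone, and vanish for $t<t_0$. Suppose that in the ball $B(x_0,4r)$ the configuration coincides with a cone that propagates tameness, and that the data are tame and in $L^q$, $q>2$, over $B(x_0,3r)$. Then $U$ is tame for $x\in B(x_0,r)$ and $t<t_0+2r/c_{\max}$.
\end{lemma}
\begin{proof}
By finite speed of propagation, $U$ coincides there with the solution in that cone whose data are cut off outside $B(x_0,3r)$.
\end{proof}

\subsection{Corners and junctions in the plane}
Let $X$ be the plane or a sector. We divide it by finitely many rays into sectors $S$ of aperture $\omega_S<\pi/4$, on each of which $\kappa_S:=1/c$ is constant. For $\Re s>0$, define the bilinear forms
\[
a_{s,S}(u,\varphi):=\int_S(\nabla u\cdot\nabla\varphi+s^2\kappa_S^2u\varphi)\di x,\qquad a_s:=\sum_Sa_{s,S}.
\]
Let $R_s:V^*\to V$ be the solution operator of $a_s$. It exists by the Lax--Milgram lemma, applied to $\bar s\,a_s(u,\bar\varphi)$, and it is holomorphic in $s$. The pairing $\langle\fg,\fg'\rangle_s:=\fg(R_s\fg')$ on $V^*$ is symmetric.

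Let $S$ be bounded by the rays $\ell=\IR_+e$ and $\ell'=\IR_+e'$, with $|e|=|e'|=1$. For $\Re z,\Re z'>0$, put $E_{z,z'}(ae+be'):=\exp(-za-z'b)$, and define four functionals on $V$:
\begin{align*}
\fm_S(z,z')u&:=\int_SuE_{z,z'}\di x,&\ft_\ell(z)u&:=\int_0^\infty u(re)\exp(-zr)\di r,\\
\fn_{S,\ell}(z)u&:=a_{s,S}(u,E_{z,s}-E_{s,s}),&\fo_Su&:=a_{s,S}(u,E_{s,s}).
\end{align*}
The functional $\fn_{S,\ell}$ is a weak substitute for the Laplace transform of the normal derivative. We call $\fo_S$ \emph{outgoing}, and likewise $\ft_\ell(z)$ and $\fn_{S,\ell}(z)$ if $|\arg(z/s)|\le\pi/4$. Finally, set
\[
\gamma(z,z'):=\frac{z'-z\cos\omega_S}{\sin\omega_S},\qquad p_S(z,z'):=s^2\kappa_S^2-z^2-\gamma(z,z')^2.
\]

\begin{lemma}\label{lem:rec}
Let $z_1,z_2,s$ have positive real parts, and let $p_S(z_1,z_2)\ne0$. Then
\[
\fm_S(z_1,z_2)=a_s(\cdot,\varphi)+\fg,
\]
where $\fg$ is a linear combination of outgoing functionals, and $\varphi\in V$ is on each sector a linear combination of exponentials $E_{z,z'}$ with $\Re z,\Re z'>0$. The number of terms is bounded independently of $(z_1,z_2,s)$, and all coefficients and exponents are semialgebraic functions of $(z_1,z_2,s)$.
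\end{lemma}
\begin{proof}
We write $\equiv$ for equality up to a functional $a_s(\cdot,\varphi)$, with $\varphi$ of the stated form.

\emph{Step 1: two relations.} The outward normal derivative of $E_{z,z'}$ is $\gamma(z,z')E_{z,z'}$ on $\ell$, and $\gamma(z',z)E_{z,z'}$ on $\ell'$. The function $E_{z,z'}-E_{z,s}-E_{s,z'}+E_{s,s}$ belongs to $H^1_0(S)$. Green's formula for $a_{s,S}(u,E_{z,z'})$ therefore gives
\begin{equation}\label{eq:global}
p_S(z,z')\,\fm_S(z,z')+\gamma(z,z')\,\ft_\ell(z)+\gamma(z',z)\,\ft_{\ell'}(z')\equiv\fn_{S,\ell}(z)+\fn_{S,\ell'}(z')+\fo_S.
\end{equation}
The function $E_{z,s}-E_{s,s}$ vanishes on $\ell'$, and its trace on $\ell$ is the same for the one or two sectors adjacent to $\ell$. Unless $\ell$ is a Dirichlet ray, these pieces extend by zero to an element of $V$. Thus
\begin{equation}\label{eq:ray}
\ft_\ell(z)=0\ \text{ if $\ell$ is a Dirichlet ray},\qquad\sum_{S\text{ adjacent to }\ell}\fn_{S,\ell}(z)\equiv0\ \text{ otherwise}.
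\end{equation}
By \eqref{eq:global}, it suffices to reduce $\ft_\ell(z)$ and $\fn_{S,\ell}(z)$ to outgoing functionals.

\emph{Step 2: one reduction.} Let $\zeta:=z/s$ satisfy $|\arg\zeta|>\pi/4$. Since $|\arg\zeta|<\pi$, it is not real, and by symmetry we assume $\Im\zeta>0$. For each $S$ adjacent to $\ell$, write $\zeta=\kappa_S\cos(\theta-i\tau)$ with $0<\theta<\pi$ and $\tau>0$. Set
\begin{align*}
g_S&:=\kappa_S\sin(\theta-i\tau)=\sqrt{\kappa_S^2-\zeta^2},\qquad\Re g_S>0,\\
\zeta_S&:=\kappa_S\cos(\theta-\omega_S-i\tau)=\zeta\cos\omega_S+g_S\sin\omega_S,\qquad z_S:=s\zeta_S.
\end{align*}
From $\arg\zeta>\pi/4$ we get $\theta>\pi/4>\omega_S$. So $\zeta_S$ is obtained by moving $\zeta$ clockwise along the upper half of an ellipse centred at the origin, and $0<\arg\zeta_S<\arg\zeta$. Hence $\arg z_S$ lies between $\arg s$ and $\arg z$, and $\Re z_S>0$. Since $\gamma(z,z_S)=sg_S$ and $p_S(z,z_S)=0$, relation \eqref{eq:global} becomes
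\[
\fn_{S,\ell}(z)-sg_S\,\ft_\ell(z)\equiv\gamma(z_S,z)\,\ft_{\ell'}(z_S)-\fn_{S,\ell'}(z_S)-\fo_S.
\]
As $\Re\sum_Sg_S>0$, these equations and \eqref{eq:ray} can be solved for $\ft_\ell(z)$ and the $\fn_{S,\ell}(z)$. They are thereby expressed, with semialgebraic coefficients, through the $\fo_S$ and functionals with the new exponents $z_S$. We repeat the reduction for those that are not yet outgoing.

\emph{Step 3: termination.} In the notation of Step 2,
\[
\Re\zeta_S-\Re\zeta=2\kappa_S\cosh\tau\,\sin\big(\theta-\tfrac{\omega_S}2\big)\sin\tfrac{\omega_S}2\ge c_1\max\{\kappa_-,|\zeta|\},\qquad\big||\zeta_S|^2-|\zeta|^2\big|\le\kappa_+^2,
\]
where $c_1:=\min_S2\sin^2(\omega_S/2)$, and $\kappa_\pm$ are the extreme values of $\kappa_S$. Let $\zeta_0,\dots,\zeta_m$ arise from $m$ successive reductions, and set $R:=\max_j|\zeta_j|$. Then $|\zeta_j|^2\ge R^2-m\kappa_+^2$ for all $j$, and
\[
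2R\ge\Re\zeta_m-\Re\zeta_0\ge c_1m\max\big\{\kappa_-,\ (R^2-m\kappa_+^2)_+^{1/2}\big\}.
\]
If $R^2\ge2m\kappa_+^2$, this gives $m\le2\sqrt2/c_1$. Otherwise it gives $m\le8\kappa_+^2/(c_1\kappa_-)^2$. The recursion thus has bounded depth. It branches according to semialgebraic conditions, so the lemma follows.
\end{proof}

\begin{proposition}\label{prop:plane}
Every planar tangent cone propagates tameness.
\end{proposition}
\begin{proof}
Fix two sectors $S,S'$. For $Z=(z_1,\dots,z_4,s)$ with positive real parts, set
\[
\cM(Z):=\langle\fm_S(z_1,z_2),\fm_{S'}(z_3,z_4)\rangle_s.
\]
This is the Laplace transform, in all five variables, of the fundamental solution on $S\times S'\times\IR_+$. It is holomorphic, and bounded when all real parts are at least $\varepsilon>0$. By dilation invariance, it is positively homogeneous of degree $-4$. Write $\bone:=(1,\dots,1)\in\IR^5$.

\emph{Step 1: the function $\xi\mapsto\cM(\bone+i\xi)$ is tame on $\IR^5$.} For almost all $\xi$, Lemma~\ref{lem:rec} gives $\fm_S=a_s(\cdot,\varphi)+\fg$ and $\fm_{S'}=a_s(\cdot,\varphi')+\fg'$. Hence
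\[
\cM=\fm_{S'}(\varphi)+\fg(\varphi')+\langle\fg,\fg'\rangle_s.
\]
The first two terms are sums of integrals of exponentials over sectors and rays, and so are semialgebraic. The third is a combination, with semialgebraic coefficients, of pairings $G(z,z',s)$ of two outgoing functionals; for $\fo_S$ we use the dummy exponent $s$.

Each $G$ is holomorphic when its three arguments have positive real parts. It is positively homogeneous of degree $-j$, where $j\in\{0,1,2\}$ counts the functionals of the form $\ft_\ell$. The numbers $\mu\in\IC$ for which $\mu z,\mu z',\mu s$ have positive real parts form an open convex cone. This cone contains $1$ and, because the functionals are outgoing, also $1/s$. Analytic continuation in $\mu$ gives
\[
G(z,z',s)=s^{-j}G(z/s,z'/s,1).
\]
For $s=1$ and $|\arg\zeta|\le\pi/3$, the $V^*$ norms of $\ft_\ell(\zeta)$ and $\fn_{S,\ell}(\zeta)$ are $O(|\zeta|+|\zeta|^{-1})$. Lemma~\ref{lem:basic}(iii) now shows that $G(z/s,z'/s,1)$ is a tame function of $\xi$.

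\emph{Step 2: inversion.} The function $\cM_2:=\cM/(z_1z_2z_3z_4s)^2$ is the Laplace transform of the continuous function
\[
\cK(y):=(2\pi)^{-5}\int_{\IR^5}e^{y\cdot(\varepsilon\bone+i\xi)}\cM_2(\varepsilon\bone+i\xi)\di\xi,\qquad y\in\IR_+^5,
\]
which does not depend on $\varepsilon>0$. By homogeneity,
$\varepsilon^9\cK(y)=(2\pi)^{-5}\int e^{\varepsilon y\cdot(\bone+i\xi)}\cM_2(\bone+i\xi)\di\xi$.
Multiply by $e^{-\varepsilon(1+y\cdot\bone)}$ and integrate over $\varepsilon>0$ to obtain
\[
\cK(y)=\frac{(1+y\cdot\bone)^{10}}{9!\,(2\pi)^5}\int_{\IR^5}\frac{\cM_2(\bone+i\xi)}{1-iy\cdot\xi}\di\xi.
\]
After the substitution $\xi_j=\tau_j/(1-|\tau_j|)$, $\tau\in(-1,1)^5$, the integrand is bounded and tame. By Lemma~\ref{lem:int}, $\cK$ is tame on bounded boxes.

\emph{Step 3: the solution.} Let $f$ be as in Lemma~\ref{lem:smooth}, supported over $S'$. Use the oblique coordinates $(a,b)$ on $S$ and $(a',b')$ on $S'$, and set
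\[
W(a,b,t,\lambda):=\int_0^t\!\!\int_{\IR_+^2}\cK(a,b,a',b',t-t')\,\big(\partial_{a'}^2\partial_{b'}^2\partial_{t'}^2f\big)(a',b',t',\lambda)\di a'\di b'\di t'.
\]
By Lemma~\ref{lem:int}, $W$ is tame on bounded boxes. The Laplace transform of $\cK$ in $(a,b,t)$ is $(z_1z_2s)^{-2}\fm_S(z_1,z_2)R_s\chi_{a',b'}$, where $\chi_{a',b'}(\tilde a,\tilde b):=(a'-\tilde a)_+(b'-\tilde b)_+$ on $S'$. To see this, take the remaining two transforms. Integration by parts then shows that the Laplace transform of $W$ is $(z_1z_2)^{-2}\fm_S(z_1,z_2)R_s\hat f(s)$, where $\hat f$ is the transform of $f$ in time. Consequently,
\[
\sin\omega_S\;U|_S=\partial_a^2\partial_b^2W
\]
in the sense of distributions. Since $U\in L^2$, it agrees almost everywhere with the classical derivative, which is tame.
\end{proof}

\subsection{Edges and vertices of polyhedra}
In this subsection $d=3$ and, after rescaling time, $c=1$.

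\begin{proposition}\label{prop:edge}
If $X'$ is the plane or a planar sector, then $X'\times\IR$ propagates tameness.
\end{proposition}
\begin{proof}
Let $f(x',y,t,\lambda)$ be as in Lemma~\ref{lem:smooth}, and let $\Lambda'$ be the operator $\Lambda$ of $X'$. The function
$C(\cdot,\tau;y,t,\lambda):=\cos(\tau\sqrt{\Lambda'})f(\cdot,y,t,\lambda)$
is the second $\tau$-derivative of the solution in $X'$ with the $\tau$-independent source $f$. It is tame for $0<\tau<T$ by Proposition~\ref{prop:plane}, with parameters $(y,t,\lambda)$. It has bounded support and is uniformly bounded in $H^1(X')$, so it lies in every $L^q$, $q<\infty$.

Poisson's formula
$|\xi|^{-1}\sin(t|\xi|)=\frac1{2\pi}\int_{|p|<t}(t^2-|p|^2)^{-1/2}e^{ip\cdot\xi}\di p$ holds for $\xi\in\IR^2$. Applied to the commuting pair $(\sqrt{\Lambda'},-i\partial_y)$, it gives
\[
U(x',y,t,\lambda)=\frac1\pi\int_0^t\int_{\tau>0,\ \tau^2+y'^2<t'^2}\frac{C(x',\tau;y-y',t-t',\lambda)}{\sqrt{t'^2-\tau^2-y'^2}}\di\tau\di y'\di t'.
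\]
The integrand is tame and belongs to $L^{4/3}$, so Lemma~\ref{lem:int} applies.
\end{proof}

\begin{proposition}\label{prop:vertex}
Every tangent cone $X$ of a homogeneous polyhedron propagates tameness.
\end{proposition}
\begin{proof}
Let $Y:=X\cap\mathbb S^2$, $r:=|x|$ and $\nu:=(\frac14-\Delta_Y)^{1/2}$, with the boundary conditions of $X$. Call a function $g(\cdot,\lambda)$ on $Y$, with $\lambda$ in a bounded set, \emph{admissible} if it is bounded in $\operatorname{dom}\nu\subset H^1(Y)$ uniformly in $\lambda$, and $g(x/r,\lambda)$ is tame for $1<r<2$. Such a function lies in every $L^q$, $q<\infty$. It is also tame on any bounded range of $r$: substitute $\varrho x/r$ for $x$, and integrate over $1<\varrho<2$.

Tameness with respect to an angle $s\in(0,\pi)$ will refer to the coordinate $\tan(s/4)$. In this coordinate, $\cos s$, $\sin s$, the addition of angles and their division by an integer are semialgebraic. In Steps 1 and 3, $g$ is admissible.

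\emph{Step 1: $\cos(s\nu)g$, with the additional parameter $s\in(0,\pi)$, and $\cos(\pi\nu)g$ are admissible.} We have $\Delta=r^{-5/2}((r\partial_r)^2-\nu^2)r^{1/2}$. It follows that
\[
u:=r^{-1/2}\cos\big(\nu\arcsin(t/r)\big)g
\]
solves the wave equation for $|t|<r$, with Cauchy data $(r^{-1/2}g,0)$. For $1<r<2$ and small $t>0$, it equals $\partial_t^2U$, where $U$ solves \eqref{eq:W} with the source $r^{-1/2}g$ restricted to $\frac12<r<3$. Away from its vertex, $X$ is locally a cone as in Proposition~\ref{prop:edge}. By Lemma~\ref{lem:local} and a finite covering, $u$ is tame for $1<r<2$ and $0<t<t_0$, with $t_0$ depending only on $X$. We integrate $\varrho^{1/2}u(\varrho x/r,\varrho\sin s)$ over $1<\varrho<2$, and find that $\cos(s\nu)g$ is admissible for $0<s<2s_0$, for some $s_0>0$.

If $g$ already has $s\in(0,s_0)$ among its parameters, then $\cos((s+s')\nu)g$ is admissible with the further parameter $s'\in(0,s_0)$. It is Lipschitz in $s'$ with values in $L^2(Y)$, so Lemma~\ref{lem:moll}(ii) allows us to set $s'=0$. Thus all powers $\cos(s\nu)^jg$ are admissible for $s<s_0$. Now use $\cos(s\nu)=T_m(\cos(s\nu/m))$, where $T_m$ is a Chebyshev polynomial and $m>\pi/s_0$. The value $s=\pi$ is again reached by Lemma~\ref{lem:moll}(ii).

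\emph{Step 2: the orthonormal eigenfunctions $\psi_j$ of $\nu$, with eigenvalues $\nu_j$, are admissible, with a common type and norms at most $C^{\nu_j}$.} The function $h:=r^{\nu_j-1/2}\psi_j$ is harmonic and satisfies the boundary conditions. Its $L^2$ norm $\N h$ on $\frac12<r<3$ is at most $C^{\nu_j}$. We recall the standard edge estimate, cf.\ \cite{CDN}. Near a point with $1\le r\le2$, write $X$ as $X'\times\IR$, with coordinates $(x',y)$. Caccioppoli's inequality on $k$ nested balls bounds the local $L^2$ norm of $\partial_y^kh$ by $C^{k+1}k!\N h$. After odd or even reflection in at most one face, $\partial_y^kh$ is harmonic in a ball about $(x',y)$ of radius proportional to $|x'|$. Hence
\[
|\partial_{x'}^\alpha\partial_y^kh(x',y)|\le C^{|\alpha|+k+1}\alpha!\,k!\,|x'|^{-|\alpha|-3/2}\N h.
\]
By Taylor expansion, $h$ is locally tame with respect to the polynomials $x_1',x_2',y$. A finite covering and multiplication by $r^{1/2-\nu_j}$ prove the claim.

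\emph{Step 3: $\varrho^\nu g$ is admissible, with the additional parameter $\varrho\in(0,1)$.} For integers $m\ge1$, set
\[
\phi_m(\varrho,\nu):=\frac1\pi\int_0^\pi\frac{1-\varrho^2}{1-2\varrho\cos s+\varrho^2}\Big(\frac{2\varrho(1+\cos s)}{(1+\varrho)^2}\Big)^m\cos(s\nu)\di s.
\]
For a real number $\nu\ge m+1$, integrate
\[
\frac{1}{2\pi i}\,\frac{(1-\varrho^2)\,\zeta^{\nu-m}(1+\zeta)^{2m}}{(\zeta-\varrho)(1-\varrho\zeta)}
\]
over the boundary of the unit disc slit along $[-1,0]$. The integral equals $\varrho^{\nu-m}(1+\varrho)^{2m}$. The circle contributes $\varrho^{-m}(1+\varrho)^{2m}\phi_m$, and the slit at most $1/\pi$ in modulus. Since $(1+\varrho)^2\ge4\varrho$, we get $|\varrho^\nu-\phi_m(\varrho,\nu)|\le4^{-m}$. Therefore
\[
g_m:=\phi_m(\varrho,\nu)g+\sum_{\nu_j<m+1}(g,\psi_j)\big(\varrho^{\nu_j}\psi_j-\phi_m(\varrho,\nu)\psi_j\big)
\]
satisfies $\N{g_m-\varrho^\nu g}_{L^2(Y)}\le4^{-m}\N g_{L^2(Y)}$.

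The Poisson kernel is semialgebraic and belongs to $L^{3/2}$ in $(\varrho,s)$. The $m$th power in $\phi_m$ is at most one, and has a fixed type and tame norm at most $2^m$ by Lemma~\ref{lem:alg}. The sum has $O(m^2)$ terms. By Steps 1 and 2 and Lemma~\ref{lem:int}, the $g_m$ have a common type and tame norms $O(C^m)$. Lemma~\ref{lem:lim} shows that $\varrho^\nu g$ is tame. It is bounded in $\operatorname{dom}\nu$ because $\varrho^\nu$ is a contraction.

\emph{Step 4: the solution.} By the formula of Cheeger--Taylor \cite[\S3]{CT}, which follows from separation of variables and Macdonald's Bessel integral,
\[
\frac{\sin(t\sqrt\Lambda)}{\sqrt\Lambda}f\,(r,\cdot)=\frac1\pi\int_0^\infty(rr')^{-1/2}\,\mathcal E(t,r,r')f(r',\cdot)\,r'^2\di r',
\]
where
\[
\mathcal E=\begin{cases}\displaystyle\int_0^\pi(t^2-d_1^2)_+^{-1/2}\cos(s\nu)\di s,&t<r+r',\\[3mm]
\displaystyle\cos(\pi\nu)\int_0^1(d_2^2-t^2)_+^{-1/2}\varrho^\nu\,\frac{\mathrm d\varrho}\varrho,&t>r+r'.\end{cases}
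\]
Here $d_1^2:=r^2+r'^2-2rr'\cos s$ and $d_2^2:=r^2+r'^2+rr'(\varrho+\varrho^{-1})$, and $a_+^{-1/2}:=0$ for $a\le0$.

If $f$ is as in Lemma~\ref{lem:smooth}, then $f(r'\cdot,t',\lambda)$ is admissible with parameters $(r',t',\lambda)$. By Steps 1 and 3, Duhamel's formula expresses $U$ as an integral of admissible functions against semialgebraic kernels. These kernels are in $L^{3/2}$ on bounded sets, because
\[
(t^2-d_1^2)_+^{-1/2}\le|t-d_1|^{-1/2}|r-r'|^{-1/2},\qquad
\int_0^T(d_2^2-t^2)_+^{-3/4}\di t\lesssim d_2^{-3/2}\le\Big(\frac\varrho{rr'}\Big)^{3/4}.
\]
The integrands are thus tame and in $L^{4/3}$, and Lemma~\ref{lem:int} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{th:reg}}\label{s:glue}
The fields $\cL\bu_g$ and $\bu_g(\cdot,0)$ are bounded, and they are tame by Lemmas~\ref{lem:basic} and~\ref{lem:moll}(ii). We may therefore assume that $\bu_g=0$, and also that $q\le6$. The data \eqref{eq:fG} of $U=J^2v$ are in $L^q$, and tame by Lemma~\ref{lem:int}. By Sobolev's embedding, $U,\partial_tU\in L^q(Q)$.

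Cover $\overline\Omega$ by finitely many balls $B(x_i,r_i)$ such that the configuration coincides with its tangent cone in $B(x_i,4r_i)$, and put $\tau:=\min_ir_i/c_{\max}$. We show by induction that $U$ is tame for $t<j\tau$. This is trivial for $j=0$. Suppose that it holds for some $j$. Let $\chi(t)$ be a piecewise polynomial of class $C^2$ that vanishes for $t\le(j-1)\tau$ and equals one for $t\ge j\tau$. Then $\chi U$ solves \eqref{eq:W} with data
\[
\chi f+c^{-2}(2\chi'\partial_tU+\chi''U)\qquad\text{and}\qquad\chi\bG,
\]
which are tame and in $L^q$. By Lemma~\ref{lem:local} and Proposition~\ref{prop:plane} or~\ref{prop:vertex}, $\chi U$ is tame for $t<\min\{(j+1)\tau,T\}$, and hence so is $U$. After finitely many steps, $U$ is tame in $Q$. So are $v=\partial_t^2U$ and $\bsigma=\partial_t(\bG-\nabla U)$.\qed

\section{Space--time DG discretization: Notation}\label{s:Mesh}
\subsection{Geometric meshes}
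Let $\cS$ be a finite set of nonconstant real polynomials in $(x,t)$, scaled so that $|P|\le1$ on $Q$. We require that their zero sets include the hyperplanes that contain the faces of $Q$ and the material interfaces. Fix a grading factor $\varsigma\in(0,1)$. The \emph{geometric mesh} $\cT_L$ with $L$ layers consists of the connected components of
\[
Q\setminus\bigcup_{P\in\cS}P^{-1}\big(\{0,\pm\varsigma,\pm\varsigma^2,\dots,\pm\varsigma^L\}\big).
\]
For any two points $\xi,\xi'$ of an element and any $P\in\cS$,
\begin{equation}\label{eq:osc}
|P(\xi')-P(\xi)|\le(\varsigma^{-1}-1)|P(\xi)|+\varsigma^L.
\end{equation}
Let $\bV_p(\cT_L)$ be the space of $\IR^{d+1}$-valued functions that are polynomials of total degree at most $p$ on each element.

By Warren's theorem \cite{War}, the complement of $m$ real algebraic hypersurfaces of bounded degree in $\IR^n$ has $O(m^n)$ components. By Crofton's formula, each such hypersurface has uniformly bounded area in a fixed ball. If $\cF$ denotes the union of the interior faces, we thus have
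\begin{equation}\label{eq:count}
\#\cT_L\lesssim L^{d+1},\qquad|\cF|\lesssim L,\qquad\dim\bV_p(\cT_L)\lesssim(Lp)^{d+1}.
\end{equation}
The elements are bounded semialgebraic open sets, so the Gauss--Green formula holds on them. No other property of their shape will be needed.

\subsection{Faces, averages and jumps}
Set $\cF^0:=\Omega\times\{0\}$, $\cF^T:=\Omega\times\{T\}$, $\cF^{\rm D}:=\GD\times(0,T)$ and $\cF^{\rm N}:=\GN\times(0,T)$. At almost every point of $\cF$, choose a unit normal $(\bn^x,n^t)$, pointing from the side $-$ to the side $+$, and put
\[
\jmp\bz:=\bz^--\bz^+,\qquad\mvl\bz:=\tfrac12(\bz^-+\bz^+),\qquad
\sA_n:=\begin{pmatrix}c^{-2}n^t&(\bn^x)^\top\\ \bn^x&n^tI_d\end{pmatrix}.
\]
The matrix $\sA_n$ is single-valued, since $n^t=0$ wherever $c$ jumps. We write $\cL_h$ for $\cL$ applied elementwise, and $\nabla_h$ for the elementwise space--time gradient.

\section{Space--time DG discretization: Formulation}\label{s:DG}
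\subsection{The discrete problem}
Fix $0<b_0\le b_1$. We choose functions $\alpha,\beta$ on the lateral boundary with values in $[b_0,b_1]$, and a symmetric matrix field $\sB$ on $\cF$ with
\begin{equation}\label{eq:flux}
b_0\sA_n^2\le\sB\le b_1|\sA_n|.
\end{equation}
The upwind flux corresponds to $\sB=\frac12|\sA_n|$. The fluxes of \cite{BMPS} correspond to $\sB=\frac12\sA_0$ on horizontal faces and to $\sB=\operatorname{diag}(\alpha,\beta\,\bn^x\otimes\bn^x)$ on vertical ones. For $\bu=(v,\bsigma)$ and $\bz=(w,\btau)$, with $\sigma_n:=\bsigma\cdot\bn_\Omega$ and $\tau_n:=\btau\cdot\bn_\Omega$, define
\begin{align*}
\cA(\bu,\bz):={}&\int_Qe^{-t}\cL_h\bu\cdot(\bz+\cL_h\bz)+\int_\cF e^{-t}\big(\sB\jmp\bu\cdot\jmp\bz-\sA_n\jmp\bu\cdot\mvl\bz\big)+\int_{\cF^0}\sA_0\bu\cdot\bz\\
&+\int_{\cF^{\rm D}}e^{-t}v(\alpha w-\tau_n)+\int_{\cF^{\rm N}}e^{-t}\sigma_n(\beta\tau_n-w),\\
\ell(\bz):={}&\int_Qe^{-t}\bF\cdot(\bz+\cL_h\bz)+\int_{\cF^0}\sA_0\bu_0\cdot\bz+\int_{\cF^{\rm D}}e^{-t}\gD(\alpha w-\tau_n)+\int_{\cF^{\rm N}}e^{-t}\gN(\beta\tau_n-w).
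\end{align*}
The method reads:
\begin{equation}\label{eq:DG}
\text{find }\bu_h\in\bV_p(\cT_L)\text{ such that }\cA(\bu_h,\bz)=\ell(\bz)\quad\forall\bz\in\bV_p(\cT_L).
\end{equation}

\subsection{Well-posedness and abstract error estimate}
The exact solution need not have square-integrable traces on the skeleton. We therefore compare $\bu_h$ with a more regular field that has a small residual.

\begin{proposition}\label{prop:abs}
Problem \eqref{eq:DG} has a unique solution. Let $\by$ be Lipschitz on each element, with $\by-\bu_g\in H^1(0,T;L^2(\Omega))\cap L^2(0,T;V\times H_{\mathrm N})$, and set
\[
\mathcal R(\by):=\N{\cL\by-\bF}_{L^2(Q)}+\N{\by(\cdot,0)-\bu_0}_{L^2(\Omega)}.
\]
Then, for all $\bpi\in\bV_p(\cT_L)$, with a constant independent of $L$ and $p$,
\[
\N{\bu-\bu_h}_{L^2(Q)}+\N{\bu-\bu_h}_{L^2(\cF^T)}\lesssim\mathcal R(\by)+\N{\cL_h(\by-\bpi)}_{L^2(Q)}+L^{1/2}\N{\by-\bpi}_{L^\infty(Q)}.
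\]
\end{proposition}
\begin{proof}
For an elementwise Lipschitz field $\be=(v,\bsigma)$, integration by parts gives
\begin{align}\label{eq:ibp}
\cA(\be,\bz)={}&\int_Qe^{-t}\big(\sA_0\be\cdot\bz+(\cL_h\be-\be)\cdot\cL_h\bz\big)+\int_\cF e^{-t}\big(\sB\jmp\be+\sA_n\mvl\be\big)\cdot\jmp\bz\\
&+\int_{\cF^T}e^{-t}\sA_0\be\cdot\bz+\int_{\cF^{\rm D}}e^{-t}(\sigma_n+\alpha v)w+\int_{\cF^{\rm N}}e^{-t}(v+\beta\sigma_n)\tau_n.\nonumber
\end{align}
Averaging this expression and the definition of $\cA$, we get $\cA(\bz,\bz)=\N\bz\DG^2$, where
\begin{align*}
\N\bz\DG^2:={}&\int_Qe^{-t}\big(\tfrac12\sA_0\bz\cdot\bz+|\cL_h\bz|^2\big)+\int_\cF e^{-t}\sB\jmp\bz\cdot\jmp\bz\\
&+\frac12\int_{\cF^0\cup\cF^T}e^{-t}\sA_0\bz\cdot\bz+\int_{\cF^{\rm D}}e^{-t}\alpha w^2+\int_{\cF^{\rm N}}e^{-t}\beta\tau_n^2.
\end{align*}
This is a norm, so \eqref{eq:DG} is uniquely solvable. By \eqref{eq:ibp}, \eqref{eq:flux} and \eqref{eq:count},
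\[
|\cA(\be,\bz)|\lesssim\big(\N{\cL_h\be}_{L^2(Q)}+L^{1/2}\N\be_{L^\infty(Q)}\big)\N\bz\DG.
\]
The field $\by$ satisfies the boundary conditions. Since $\cL\by\in L^2(Q)$, we have $\sA_n\jmp\by=0$, and then $\sB\jmp\by=0$ by \eqref{eq:flux}. Therefore $|\cA(\by,\bz)-\ell(\bz)|\lesssim\mathcal R(\by)\N\bz\DG$. For $\bz:=\bu_h-\bpi$, we insert these two bounds in
\[
\N\bz\DG^2=\ell(\bz)-\cA(\by,\bz)+\cA(\by-\bpi,\bz).
\]
Finally, \eqref{eq:energy} bounds $\bu-\by$ by $\mathcal R(\by)$, and the triangle inequality gives the assertion.
\end{proof}

\section{Approximation and Galerkin error estimates}\label{s:Err}
\subsection{Regularization of the solution}
We need comparison fields whose type does not depend on the size of the residual. This is what the kernels \eqref{eq:kernel} provide.

\begin{proposition}\label{prop:reg}
Assume {\rm(D)} and {\rm(G)}. There are $a,k>0$, finitely many polyhedral sets $\Pi_j\subset\IR^d$, and moderate families $\bg_{j,\eta}$ on $\IR^{d+1}$, with supports in a fixed ball and $W^{1,\infty}$ norms $O(\eta^{-k})$, such that
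\[
\by_\eta:=\bu_g+\sum_j1_{\Pi_j}(x)\,\bg_{j,\eta}
\]
satisfies $\by_\eta-\bu_g\in H^1(0,T;L^2(\Omega))\cap L^2(0,T;V\times H_{\mathrm N})$ and $\mathcal R(\by_\eta)\lesssim\eta^a$.
\end{proposition}
\begin{proof}
As in \S\ref{s:glue}, we may assume that $\bu_g=0$. We extend $\bF$ by zero and apply Theorem~\ref{th:reg} on $(0,T+1)$. The exponents $a,k>0$ may change from line to line.

\emph{Step 1: higher integrability.} By (G), the pair $(\Omega,\GN)$ is regular in the sense of Gr\"oger. His theorem \cite{Gro} states that $1-\Delta$, with the mixed boundary conditions, is then an isomorphism from $W^{1,q_1}_{\GD}(\Omega)$ onto the dual of $W^{1,q_1'}_{\GD}(\Omega)$, for all $q_1>2$ close enough to $2$. We apply it to \eqref{eq:W} and \eqref{eq:fG} at each time, using $\partial_t^2U=v\in C^0(L^2)$. This gives $J\bu\in L^{q_1}(\Omega\times(0,T+1))$ for some $q_1\in(2,q]$.

\emph{Step 2: mollification in time.} Set $\bu^\eta(t):=\int k_\eta(\tau)\bu(t+\tau)\di\tau$, and define $\bF^\eta$ likewise. On $[0,T]$, the field $\bu^\eta$ takes values in $V\times H_{\mathrm N}$, and $\cL\bu^\eta=\bF^\eta$. By Lemma~\ref{lem:moll}(i), $\N{\bF^\eta-\bF}_{L^2(Q)}\lesssim\eta^a$.

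Remove from $\bu_0$ a boundary strip of width $2\varepsilon$, and apply a standard mollifier of radius $\varepsilon$. The result lies in $C_0^\infty(\Omega)$ and has $H^1$ norm $O(1/\varepsilon)$. By H\"older's inequality and Lemma~\ref{lem:moll}(i), it differs from $\bu_0$ by $O(\varepsilon^a)$ in $L^2$. Hence $\N{\bu(\tau)-\bu_0}_{L^2}\lesssim\varepsilon^a+\tau/\varepsilon+\tau^{1/2}$. With $\varepsilon=\tau^{1/2}$, we conclude that $\mathcal R(\bu^\eta)\lesssim\eta^a$.

The fields $\bu^\eta$ and $\partial_t\bu^\eta$ are convolutions of $J\bu$ with derivatives of $k_\eta$. They are moderate, with $L^{q_1}(Q)$ norms $O(\eta^{-k})$. By the equation, the same is true of $\nabla v^\eta$ and $\nabla\cdot\bsigma^\eta$.

\emph{Step 3: mollification in space.} Take a continuous, piecewise linear partition of unity $(\chi_i)$ subordinate to the balls of \S\ref{s:glue}. We choose $r_0$ in \eqref{eq:kernel} so small that the supports below stay in $B(x_i,2r_i)$. If $x_i\in\Omega$, we convolve $\chi_i\bu^\eta$ with $k_\varepsilon$ in each space variable.

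If $x_i\in\partial\Omega$, we use the map in (G) to transport $\chi_iv^\eta$ as a scalar, and $\chi_i\bsigma^\eta$ by the Piola transformation, to $\{y_1,y_2>0\}$. We extend both by zero. For $l=1,2$, we convolve a component with $k_\varepsilon(y_l)$ if its trace, respectively its normal trace, has to vanish on $\{y_l=0\}$. Otherwise we convolve it with $k_\varepsilon(-y_l)$. If $d=3$, we also convolve with $k_\varepsilon(y_3)$. The first kind of convolution crosses only a face across which the extension by zero is in $H^1$, respectively $H(\operatorname{div})$, and the result vanishes on that face. The second kind does not cross the face. In $\{y_1,y_2>0\}$, these operations thus preserve the boundary conditions and commute with the gradient, respectively the divergence, and with $\partial_t$.

We transport back, sum over $i$, and call the result $\by_\eta$. By Step 2 and Lemma~\ref{lem:moll}(i), it differs from $\bu^\eta$ by $O(\eta^{-k}\varepsilon^a)$ in $H^1(0,T;L^2)\cap L^2(0,T;V\times H_{\mathrm N})$. For $\varepsilon:=\eta^{(k+1)/a}$, we get the required bound on $\mathcal R(\by_\eta)$.

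In the coordinates $(y,t)$, each contribution is a mollification in all variables of a fixed, compactly supported, tame $L^2$ function. It is therefore moderate, with $W^{1,\infty}(\IR^{d+1})$ norm bounded by a power of $1/\eta$. The sets $\Pi_j$ are the cones on which the maps in (G) are linear, and $\IR^d$ for the interior balls.
\end{proof}

\subsection{Polynomial approximation of tame functions}
\begin{proposition}\label{prop:approx}
Let $g\in W^{1,\infty}(\IR^{d+1})$ be real, supported in a fixed ball, and tame of type $(\cP,\delta,M)$. Let $B$ be the sum of its two norms. Suppose that $\cS$ contains a multiple of every nonconstant polynomial $\partial^\mu P$, for $P\in\cP$ and $|\mu|\ge0$. There is $\varsigma_0=\varsigma_0(\cP,\delta)<1$ such that, for $\varsigma\in[\varsigma_0,1)$ and $p\ge L$, some piecewise polynomial $\pi$ of degree $p$ on $\cT_L$ satisfies
\[
\N{g-\pi}_{L^\infty(Q)}+\N{\nabla_h(g-\pi)}_{L^2(Q)}\le CBe^{-bL}.
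\]
The constants $C,b>0$ do not depend on $L$ or $p$, and depend on $g$ only through its type.
\end{proposition}
\begin{proof}
Write $n:=d+1$ and $h_0:=e^{-\varepsilon L}$, where $\varepsilon>0$ will be chosen small. We may assume that $L$ is large. Fix $K\in\cT_L$ and $\xi\in K$.

\emph{Step 1: a small shift moves $K$ away from the singular set.} For $P\in\cP$, put $N_P:=\sum_\mu|\partial^\mu P(\xi)|h_0^{|\mu|}/\mu!$. Some derivative of $P$ is a nonzero constant, so $N_P\gtrsim h_0^D$. The polynomials $y\mapsto P(\xi+h_0y)/N_P$ have coefficients of unit $\ell^1$ norm. They are bounded by one on $[0,1]^n$. By compactness, the maximum modulus of their product on this cube is bounded below by a positive constant. Hence there is $h=h_K\in[0,h_0]^n$ with
\[
|P(\xi+h)|\gtrsim N_P\gtrsim h_0^D\qquad\forall P\in\cP.
\]
For $\xi'\in K$, Taylor's formula and \eqref{eq:osc} give
\[
|P(\xi'+h)-P(\xi+h)|\le(\varsigma^{-1}-1)N_P+C\varsigma^L.
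\]
Define $\Phi=(\Phi_P)_{P\in\cP}$ by $\Phi_P(z):=(P(z)-P(\xi+h))/(\delta P(\xi+h))$. If $\varsigma$ is close enough to one, $\varepsilon D<|\log\varsigma|$ and $L$ is large, then the Euclidean norm of $\Phi$ satisfies $|\Phi|\le\frac14$ on $K+h$. Moreover, $\varpi_\cP(\xi+h)$ and the coefficients of $\Phi$ are $O(h_0^{-D})$.

\emph{Step 2: approximation on $K+h$.} Choose a regular value $r\in(\frac12,1)$ of $|\Phi|$, and let $\mathcal O\subset\IC^n$ be the component of $\{|\Phi|<r\}$ that contains the connected set $K+h$. Its closure lies in $\cU_{\cP,\delta}(\xi+h)$, and the holomorphic extension of $g$ agrees with $g$ on $K+h$. The boundary $\partial\mathcal O$ is smooth. It lies in a fixed ball and in a real hypersurface of degree at most $2D$, so its area is $O(1)$.

Write $\Phi_P(\zeta)-\Phi_P(z)=\sum_jH_{Pj}(\zeta,z)(\zeta_j-z_j)$, with the polynomials $H_{Pj}:=\int_0^1\partial_j\Phi_P(z+\tau(\zeta-z))\di\tau$, and set $s_j:=\sum_P\overline{\Phi_P(\zeta)}H_{Pj}(\zeta,z)$. For $\zeta\in\partial\mathcal O$ and $z\in K+h$,
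\[
\sum_js_j(\zeta_j-z_j)=r^2(1-\Theta),\qquad\Theta:=r^{-2}\,\overline{\Phi(\zeta)}\cdot\Phi(z),\qquad|\Theta|\le\tfrac12.
\]
As this expression does not vanish, the Cauchy--Fantappi\`e formula \cite[Chapter~IV]{Ran} gives
\[
g(z)=c_n\int_{\partial\mathcal O}\frac{g(\zeta)}{r^{2n}(1-\Theta)^n}\sum_j(-1)^{j-1}s_j\bigwedge_{l\ne j}\mathrm d_\zeta s_l\wedge\mathrm d\zeta_1\wedge\dots\wedge\mathrm d\zeta_n,
\]
with a dimensional constant $c_n$. The differential form is a polynomial in $z$ of degree at most $nD$, with coefficients $O(h_0^{-2nD})$. Truncate the power series of $(1-\Theta)^{-n}$ after $\lfloor L/D\rfloor-n$ terms, and take the real part. We obtain a polynomial $\pi_K$ of degree at most $L$ with
\[
\N{g-\pi_K}_{W^{1,\infty}(K+h)}\lesssim Bh_0^{-M_2}e^{-b_2L},
\]
where $M_2$ and $b_2>0$ do not depend on $\varepsilon$ or $K$. We require $\varepsilon M_2\le b_2/2$.

\emph{Step 3: shifting back.} Set $\pi:=\pi_K(\cdot+h_K)$ on $K$. We have $\N{g-g(\cdot+h_K)}_{L^\infty}\lesssim Bh_0$. Since $\nabla g$ is tame and bounded, Lemma~\ref{lem:moll}(i) gives $\N{\nabla g-\nabla g(\cdot+h_K)}_{L^2(K)}\lesssim Bh_0^a$. Summation over the $O(L^n)$ elements proves the assertion.
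\end{proof}

\subsection{Exponential convergence}
\begin{theorem}\label{th:main}
Assume {\rm(D)} and {\rm(G)}. There are a finite set of polynomials $\cS_0$ and a number $\varsigma_0\in(0,1)$, which depend only on $\Omega$, $\GD$, $c$, $T$, $q$ and the type of the data, with the following property. For every $\cS\supset\cS_0$ as in \S\ref{s:Mesh} and every $\varsigma\in[\varsigma_0,1)$, there are $C,b>0$ such that the solutions of \eqref{eq:IBVP} and \eqref{eq:DG} satisfy
\[
\N{\bu-\bu_h}_{L^2(Q)}+\N{\bu-\bu_h}_{L^2(\Omega\times\{T\})}\le Ce^{-bL}\qquad\text{for all }p\ge L\ge1.
\]
In particular, for $p=L$ and $N:=\dim\bV_p(\cT_L)$, the error is at most $C\exp(-b'N^{1/(2d+2)})$ for some $b'>0$.
\end{theorem}
\begin{proof}
Let $(\cP,\delta,M)$ be a common type of $\bu_g$ and of the families $\bg_{j,\eta}$ in Proposition~\ref{prop:reg}. Let $\cS_0$ contain multiples of the nonconstant polynomials $\partial^\mu P$, $P\in\cP$, and of the affine functions that define the faces of the sets $\Pi_j$. Each $1_{\Pi_j}$ is then constant on every element. We apply Proposition~\ref{prop:approx} to the components of $\bu_g$ and of each $\bg_{j,\eta}$, and use the result in Proposition~\ref{prop:abs} with $\by=\by_\eta$. For some $a,k,b_3>0$ and all $\eta\in(0,1]$, the error is
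\[
\lesssim\eta^a+\eta^{-k}L^{1/2}e^{-b_3L}.
\]
The choice $\eta=e^{-b_3L/(2k)}$ gives the first assertion. The second follows from \eqref{eq:count}.
\end{proof}

\begin{remark}[Product spaces converge only algebraically]\label{rem:lower}
The following example is a variant of the one of Greif--Urban {\rm\cite{GU}}. Take $\Omega=(0,1)^d$, $c=1$, $T\ge\frac14$, $\GD=\partial\Omega$, $v_0=1$, and let all other data vanish. For $0<x_1,t<\frac14$ and $\frac13<x_j<\frac23$, $j\ge2$, odd reflection and finite speed of propagation give $v=1_{\{x_1>t\}}$. This is the kernel of a Volterra integration operator, whose singular values are proportional to $1/(2m-1)$, $m\ge1$. Hence, for arbitrary square-integrable functions $\varphi_m$ and $\psi_m$,
\[
\Big\|v-\sum_{m=1}^N\varphi_m(x)\psi_m(t)\Big\|_{L^2(Q)}\gtrsim N^{-1/2}.
\]
The full and sparse spaces of {\rm\cite{BMPS,FMPP}} have bases of such products. They obey this lower bound for all meshes and polynomial degrees, whereas Theorem~\ref{th:main} applies to the same data.
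\end{remark}

\section{Conclusions}
We proved that acoustic waves generated by piecewise analytic data have weighted analytic regularity in space--time, in piecewise homogeneous polygons and in homogeneous polyhedra. The estimates cover stationary and travelling singularities together, after any number of interactions within a finite time. As a consequence, a coercive space--time DG method with polynomial trial functions converges exponentially on geometric meshes. One mesh family serves all data of a given type, and no diffraction coefficient has to be known to construct it.

Several questions remain. A practical method would need a small set $\cS$, close to the physical fronts, together with quadrature rules and well-conditioned bases on the curved elements. We do not know whether the exponent $1/(2d+2)$ is optimal. For heterogeneous polyhedra, what is missing is the propagation of tameness in their tangent cones; the arguments of \S\ref{s:glue} and \S\S\ref{s:Mesh}--\ref{s:Err} make no other use of homogeneity.

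\end{document}
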